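# Entire Curves, Foliations, and Varieties of General Type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth complex projective variety of general type. We prove that all entire curves in $X$ lift to leaves of finitely many algebraic foliations, defined on varieties over $X$, whose leaves project to $X$ with positive codimension. This is the Green–Griffiths–Lang conjecture with subvarieties replaced by leaves. The same foliations account for all compact curves whose degree is large compared with their genus. More generally, on a variety that is not uniruled, Vojta's inequality for the canonical bundle holds for all curves outside such leaves. The remaining implication of Lang's hyperbolicity conjecture is thereby reduced to a higher-dimensional form of McQuillan's inequality for normal bundles. We do not prove that inequality.

## 1. Introduction

An *entire curve* in a complex projective variety $X$ is a nonconstant holomorphic map $\mathbb C\to X$, and $X$ is *hyperbolic* when it has no entire curve. A smooth projective curve is hyperbolic exactly when it is of general type.

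In 1980, Green and Griffiths conjectured that no entire curve in a variety of general type is Zariski dense [GG80]. In 1986, Lang predicted that one proper closed subset contains all these curves. He also conjectured that hyperbolicity is equivalent to general type of all positive-dimensional subvarieties [Lan86, Conjecture 5.6]. In 2026, building on [OAI26], Qin and Tian proved that hyperbolicity implies general type [QT26, Theorem B]. The opposite implication would follow from the Green–Griffiths conjecture.

The classical approach to that conjecture on surfaces has two steps. The first, due to Bogomolov [Bog77] and to Green and Griffiths, places the curves in leaves of an algebraic foliation on a variety over $X$. The second shows that these leaves are not Zariski dense. McQuillan carried it out for foliations on surfaces [McQ98].

We carry out the first step in every dimension. We do not carry out the second. The leaves found here are not shown to be algebraic, so the conjectures themselves are not proved.

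### 1.1. Degeneracy along leaves

A *foliated family* over $X$ is a triple $(Z,\mathcal G,\pi)$. Here $Z$ is a smooth irreducible quasi-projective variety, $\mathcal G\subset T_Z$ is an involutive algebraic subbundle, and $\pi\colon Z\to X$ is a morphism such that $d\pi|_{\mathcal G}$ has constant rank less than $\dim X$. Small pieces of leaves then project to submanifolds of $X$ of positive codimension, depending on finitely many parameters.

The family *carries* a holomorphic map $f\colon S\to X$ from a connected Riemann surface if, outside a discrete subset of $S$, the map $f$ lifts holomorphically into one leaf. A *compact curve of genus $g$* is a nonconstant morphism from a smooth projective curve of genus $g$.

**Theorem A.** *Let $X$ be a smooth projective variety of general type and $H$ an ample line bundle. There are a constant $c$ and finitely many foliated families over $X$ which together carry every entire curve, and every compact curve $f$ of genus $g$ with $\deg f^*H>cg$.*

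The Green–Griffiths–Lang conjecture asserts that, for entire curves, one can take $\mathcal G=T_Z$ in each family.

For surfaces, Theorem A follows from the jet differentials of [GG80]. In higher dimensions the closest result is Demailly's theorem that all entire curves in $X$ satisfy a nonzero algebraic differential equation [Dem11]. Cadorel gave an algebraic proof [Cad26]. Once $\dim X\ge3$, an equation is much weaker than a foliation. For example, in the solutions of $dy=z\,dx$ the coordinate $y$ is an arbitrary function of $x$, and no finite-dimensional family of surfaces contains them all.

Demailly's induction on the equations requires a further positivity hypothesis at each stage [Dem15]. Diverio and Rousseau showed that foliations can stop it [DR15].

Algebraic degeneracy is known for general hypersurfaces of large degree [Bro17, BK24]. Guo, Hou and Xie recently proved hyperbolicity of almost every hypersurface in the optimal degrees, in large dimension [GHX26]. Theorem A has a weaker conclusion and applies to every $X$ of general type.

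### 1.2. Vojta's inequalities

Write $T_{f,L}(r)$ for the characteristic function of an entire curve $f$ with respect to a line bundle $L$.

**Theorem B.** *Let $X$ be a smooth projective variety that is not uniruled, let $H$ be ample, and let $\varepsilon>0$. There are a constant $c$ and finitely many foliated families such that every curve $f$ carried by none of them satisfies the following.*

*(i) If $f$ is entire, then $T_{f,K_X}(r)\le\varepsilon T_{f,H}(r)$ outside a set of radii of finite measure.*

*(ii) If $f$ is compact of genus $g$, then $\deg f^*K_X\le\varepsilon\deg f^*H+cg$.*

Vojta's conjectures predict these inequalities outside a proper closed subset [Voj87]. An announcement concerning his conjectures, with no proof available, is reported in [GHX26, §1.2]. We do not use it.

**Theorem C.** *Let $X$ be as in Theorem B, and let $f$ be a Zariski dense entire curve that violates (i) for some $\varepsilon>0$. There are a smooth projective variety $Z\to X$, a Zariski dense lift $\tilde f$, and a possibly singular foliation $\mathcal G$ tangent to $\tilde f$, such that*
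$$T_{\tilde f,\det N_{\mathcal G}}(r)\le-c'\,T_{\tilde f,H_Z}(r)$$
*on a set of infinite measure. Here $H_Z$ is ample and $c'>0$.*

### 1.3. Applications

Theorem C reduces Lang's conjecture to a statement about normal bundles of foliations (Corollary 6.1). We also show that Demailly's induction cannot stop at a bracket-generating distribution, whatever its canonical bundle (Corollary 6.2). Finally, we obtain a height inequality over function fields outside finitely many foliated families (Corollary 6.3).

### 1.4. Proof strategy

Suppose Theorem B fails. An ultraproduct of the offending curves gives a differential field $\mathcal K$ generated by $\mathbb C(X)$, with a degree for line bundles on all its models. This is a globally valued field in the sense of Ben Yaacov and Hrushovski [BDHS24]. The poles of its derivation have degree zero, which is a form of McQuillan's tautological inequality. We study the slope filtration of the possibly infinite-dimensional space $\Omega_{\mathcal K/\mathbb C}$.

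Section 3 shows that the degree of the span of the first $j$ derivatives of a cotangent bundle cannot grow linearly in $j$, modulo a fixed subspace. We construct jet polynomials by Demailly's concentration argument, in an algebraic form close to Cadorel's. These polynomials may all vanish on the curves. The new point is to use their first nonzero Taylor terms instead, and to count those terms by a large deviation estimate, in the spirit of Faltings and Wüstholz [FW94].

Section 4 shows that negative slopes would make $X$ uniruled. This adapts the arguments of Miyaoka [Miy87], Bost [Bos01] and Bogomolov–McQuillan [BM16] to infinite dimension, and ends with a theorem of Campana and Păun.

Together these facts force the positive part of $\Omega_{\mathcal K/\mathbb C}$ to be finite-dimensional. It is the conormal space of the required foliation. Finite-dimensional spaces of forms stable under a derivation play a similar role in nonlinear control theory [AMP95].

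## 2. Preliminaries

### 2.1. Notation and conventions

A foliation on a smooth projective variety $Y$ is a saturated involutive subsheaf of $T_Y$. A class $\alpha\in N_1(Y)_{\mathbb R}$ is *movable* if it is nonnegative on effective divisors. It defines slopes $\mu_\alpha^{\max}$ and $\mu_\alpha^{\min}$ of torsion-free sheaves. We use three results.

- **(T1)** [GKP16, Theorem 4.2]. For $\alpha$ movable, $\mu_\alpha^{\max}((E\otimes E')^{**})=\mu_\alpha^{\max}(E)+\mu_\alpha^{\max}(E')$.
- **(T2)** [CP19, Theorem 1.1]. If a nonzero foliation has $\mu_\alpha^{\min}>0$ for some movable $\alpha$, then its general leaves are algebraic and have rationally connected closures.
- **(T3)** [AK00, Theorem 2.1]. Let $k_0\subset k_1$ be finitely generated fields over $\mathbb C$, with $k_0$ algebraically closed in $k_1$. The extension is induced by a toroidal morphism $p\colon(Z,D')\to(B,E)$ of smooth projective varieties with simple normal crossing divisors.

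In (T3), the map $p^*\Omega_B(\log E)\to\Omega_Z(\log D')$ is injective on every fibre. It factors through $\Omega_Z(\log D)$, where $D=p^{-1}(E)_{\rm red}$. Hence
$$\Omega_Z(\log D)/p^*\Omega_B(\log E)\quad\text{is locally free.}\tag{2.1}$$

### 2.2. Lattices and slopes

Let $\mathcal K\supset\mathbb C$ be a field with a $\mathbb C$-derivation $\partial$. A *model* is a smooth projective variety $Y$ with a $\mathbb C$-embedding $\mathbb C(Y)\subset\mathcal K$. We write $Y'\ge Y$ if $\mathbb C(Y)\subset\mathbb C(Y')$ and the induced rational map is a morphism. Models form a directed system.

A *degree* is a family of homomorphisms $\deg\colon\operatorname{Pic}Y\to\mathbb R$, compatible with pullback and nonnegative on effective divisors. If $L$ is numerically trivial and $A$ is ample, then $\deg(A+mL)\ge0$ for all $m\in\mathbb Z$, so $\deg L=0$. Thus the degree is a movable class on each model.

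An *open model* is the complement, in a model, of an effective divisor of degree zero. Line bundles on open models have well-defined degrees, and a line bundle with a nonzero section has nonnegative degree. We call $\partial$ *tame* if, for every model $Y$, there is an open model $U\to Y$ such that
$$\partial\mathcal O_{Y,y}\subset\mathcal O_{U,u}\qquad\text{whenever }u\mapsto y.\tag{2.2}$$
The same then holds when $Y$ is an open model. **Throughout Sections 2–4, a degree is fixed and $\partial$ is tame.**

A *lattice* $\Lambda$ is a vector bundle on an open model, identified with its pullbacks. Its *span* $\Lambda_{\mathcal K}$ is its generic fibre tensored with $\mathcal K$. A linear map between spans is *integral* if it is a morphism of vector bundles on some open model. We write $\Lambda\subset\Lambda'$ for an integral inclusion.

After resolving a map to a Grassmannian, every subspace of $\Lambda_{\mathcal K}$ becomes the span of a subbundle. Subspaces and quotients therefore carry induced lattices, and degrees add in exact sequences. By taking determinants, an integral bijection $\Lambda\to\Lambda'$ gives $\deg\Lambda\le\deg\Lambda'$.

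The slope of a lattice is its degree divided by its rank. Let $\mu_{\max}$ be the supremum of the slopes of nonzero subspaces, and $\mu_{\min}$ the infimum over nonzero quotients. For a vector bundle on a model we have $\mu_\alpha^{\max}\le\mu_{\max}$, because the determinant of a subsheaf maps into the determinant of the induced lattice.

**Lemma 2.1.**

*(i) If $\mu_{\min}(\Lambda)>\mu_{\max}(\Lambda')$, every integral map $\Lambda\to\Lambda'$ is zero.*

*(ii) For each real $t$ there is a unique subspace whose induced lattice $\Lambda^{>t}$ satisfies $\mu_{\min}(\Lambda^{>t})>t\ge\mu_{\max}(\Lambda/\Lambda^{>t})$.*

*(iii) $\mu_{\max}(\Lambda\otimes\Lambda')\le\mu_{\max}(\Lambda)+\mu_{\max}(\Lambda')$.*

*Proof.* (i) Compare the two lattices induced on the image.

(ii) There is an integral injection $\Lambda\to A^{\oplus N}$ with $A$ ample, so $\mu:=\mu_{\max}(\Lambda)$ is finite. Let $\rho$ be the largest rank in which slopes of subspaces approach $\mu$. There is $\eta>0$ such that $\deg F\le\mu\operatorname{rk}F-\eta$ in all larger ranks. Since
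$$\deg(F_1+F_2)+\deg(F_1\cap F_2)\ge\deg F_1+\deg F_2,$$
only one subspace of rank $\rho$ has degree greater than $\mu\rho-\eta/2$. It therefore has slope $\mu$, and the quotient by it has smaller $\mu_{\max}$. Iterating gives the Harder–Narasimhan filtration, hence existence. Uniqueness follows from (i).

(iii) Realize a given subspace as a subbundle on an open model. Extend the bundles to reflexive sheaves on the model and apply (T1). ∎

### 2.3. Derivatives of lattices

Put $\Omega=\Omega_{\mathcal K/\mathbb C}$ and $\partial(a\,db)=\partial a\,db+a\,d\partial b$. Each model $Y$ gives a lattice $\Omega_Y$ with span in $\Omega$, and $\Omega_Y\subset\Omega_{Y'}$ when $Y'\ge Y$.

Let $\Lambda$ be a lattice with span in $\Omega$. For local frames $(\omega_a)$ of $\Lambda$, the formal symbols $\partial^i\omega_a$, $0\le i\le j$, transform by the Leibniz rule. By (2.2) they are frames of a lattice $J^j\Lambda$, which is an iterated extension of $j+1$ copies of $\Lambda$. Let $\Lambda^{(j)}$ be its image in $\Omega$. This construction preserves inclusions, and
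$$\mu_{\min}(\Lambda^{(j)})\ge\mu_{\min}(\Lambda).\tag{2.3}$$

Let $J_kY$ be the space of $k$-jets of parametrized curves in a model $Y$. The derivation defines a point $\gamma\in J_kY(\mathcal K)$. By (2.2) it extends to a morphism from an open model, and $\gamma^*\Omega_{J_kY}=J^k\Omega_Y$.

Let $\mathcal K_j$ be the field generated by the derivatives of order at most $j$ of $\mathbb C(Y)$. The span of $\Omega_Y^{(j)}$ is $W_j=\Omega_{\mathcal K_j/\mathbb C}\otimes\mathcal K$. The operator $\partial$ induces linear surjections $W_j/W_{j-1}\to W_{j+1}/W_j$. They are isomorphisms for $j\ge j_0$, for some $j_0\ge1$. Let $r$ be the eventual dimension of these quotients, so that
$$\dim W_j=rj+O(1).\tag{2.4}$$

## 3. Estimates for jets

### 3.1. Initial forms

**Lemma 3.1.** *Let $L\subset\mathcal K$ be a subfield containing $\mathbb C$, and let $x\in\mathcal K^d$. Let $N$ be the space of linear forms $\sum c_a\xi_a$ with $\sum c_a\,dx_a=0$ in $\Omega_{\mathcal K/L}$. If a polynomial $p$ with coefficients in $L$ vanishes to order at least $\nu$ at $x$, then the part of degree $\nu$ of $p(x+\xi)$ lies in $\operatorname{Sym}^\nu N$.*

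*If $(x_b)_{b\notin\Xi}$ is a transcendence basis of $L(x)/L$, then $N$ has a basis $u_a=\xi_a-\sum_{b\notin\Xi}c_{ab}\xi_b$, indexed by $a\in\Xi$. The coefficient of $u^l$ in that part equals the coefficient of $\xi^l$ in $p(x+\xi)$.*

*Proof.* Apply a derivation $\delta$ of $\mathcal K/L$ to the vanishing at $x$ of the partial derivatives of order $\nu-1$. This shows that the part of degree $\nu$ has derivative zero in the direction $\delta x$. These directions fill the annihilator of $N$, which proves the first assertion. For the second, the $dx_b$ with $b\notin\Xi$ are a basis of the span of all $dx_a$. This gives the basis of $N$. Now set $\xi_b=0$ for $b\notin\Xi$. ∎

### 3.2. The degree estimate

**Proposition 3.2.** *Let $Y$ be a model of positive dimension and let $\eta>0$. There is $j_1$ such that the images $M_j$ of $\Omega_Y^{(j)}$ in $\Omega/W_{j_1}$ satisfy*
$$\liminf_{j\to\infty}\frac{\deg M_j}{j}\le\eta.$$

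*Proof.* Put $n=\dim Y$, $\kappa=\deg K_Y$, $c_0=\operatorname{trdeg}_{\mathbb C}\mathcal K_{j_0}$ and $h_k=\sum_{j\le k}1/j$.

**Step 1. The relations and their degrees.** Choose a transcendence basis $y_1,\dots,y_n$ of $\mathbb C(Y)$. Number it so that $d\partial^jy_1,\dots,d\partial^jy_r$ form a basis of $W_j/W_{j-1}$ for $j=j_0$, and hence for all $j\ge j_0$. For these $j$, the kernel $I$ of the linear map $\partial^j\colon W_0\to W_j/W_{j-1}$ is independent of $j$. It has a basis $u_i=dy_i-\sum_{a\le r}c_{ia}dy_a$, $r<i\le n$, which defines a full flag of $I$.

Let $j_1\ge j_0$. For $j\ge j_1$, let $N_j$ be the kernel of $J^j\Omega_Y/J^{j_1}\Omega_Y\to M_j$. For $j>j_1$, the quotient $I_j=N_j/N_{j-1}$ is a lattice with span $I$, contained in $\Omega_Y$. Let $b_{ij}$, $r<i\le n$, be the degrees of its graded pieces for the flag. Then
$$e_j:=\deg M_j-\deg M_{j-1}=\kappa-\sum_{i>r}b_{ij}.\tag{3.1}$$

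Let $I_*\subset\Omega_Y$ be the lattice of top-order terms of the kernel of $J^{j_0}\Omega_Y\to\Omega$. Differentiating a regular relation gives a regular relation with the same top-order term. Hence $I_*\subset I_j\subset\Omega_Y\cap I$, and all three lattices span $I$. It follows that $|b_{ij}|\le B$ for a constant $B>0$ independent of $j$ and $j_1$. Now fix $j_1$ with
$$\frac{\eta j_1}{4B}\ge c_0+rj_0+1.\tag{3.2}$$

Suppose the conclusion fails for this $j_1$. Summation by parts gives, for all large $k$,
$$\sum_{j_1<j\le k}\frac{e_j}{j}\ge\eta h_k.\tag{3.3}$$

Call the fibre coordinates $y_{ij}$ of $J_kY\to Y$ *low* if $j\le j_1$, and *high* otherwise. Give $y_{ij}$ weight $j$. Apply Lemma 3.1 to $L=\mathbb C(Y)$ and the low coordinates of $\gamma$. This gives a lattice $N'\subset J^{j_1}\Omega_Y/\Omega_Y$, a set $\Xi'$ of low indices, and a basis of the span of $N'$. Its rank is
$$\operatorname{rk}N'=n+s-c_0,\qquad s:=rj_0+(n-r)j_1.\tag{3.4}$$
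Let $B'\ge1$ bound the degrees of the graded pieces of $N'$ for the flag given by this basis.

**Step 2. Many jet polynomials.** Choose a birational model $Y'\ge Y$ on which the pullback of $\Omega_Y$ has a full flag of subbundles, with quotients $L_1,\dots,L_n$. Let $A$ be ample on $Y'$, and choose $\epsilon\in(0,1)$ with $\epsilon(1+\deg A)\le\eta/4$. We take $k$ large and then let $m\to\infty$. From here on, constants $c,C>0$ are independent of $k$ and $m$. Put
$$\ell=\Big\lfloor\frac{mh_k}{nk}\Big\rfloor,\qquad F=K_Y^{-\ell}\otimes A^{\lfloor\epsilon\ell\rfloor}.$$

Let $\mathcal E_m$ be the pullback to $Y'$ of the bundle of polynomials of weight at most $m$ on the fibres of $J_kY\to Y$. Put $\mathcal S=H^0(Y',\mathcal E_m\otimes F)$. Let $\mathcal S'\subset\mathcal S$ consist of the polynomials that vanish to order greater than $\epsilon\ell/B'$ along the locus where the low coordinates equal those of $\gamma$.

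Order monomials lexicographically by their degrees in the variables of order $k,k-1,\dots,1$. This gives the Green–Griffiths filtration, with quotients $\bigotimes_j\operatorname{Sym}^{l_j}\Omega_Y$. The flag refines it to a filtration of $\mathcal E_m\otimes F$ whose quotients are the line bundles
$$F_l=F\otimes\bigotimes_iL_i^{\sum_jl_{ij}},\qquad l\in\Sigma:=\Big\{l\in\mathbb N^{n\times k}:\sum_{i,j} jl_{ij}\le m\Big\}.$$
For a small fixed $\theta>0$, call $l$ *good* if
$$\Big|\sum_jl_{ij}-\ell\Big|\le\theta\ell\quad\text{for all }i,\qquad m-\sum_{i,\,j>j_1}jl_{ij}\le\frac{\epsilon\ell}{B'}.$$

For good $l$ and large $m$, the class $F_l-\frac{\epsilon\ell}{2}A$ is ample. Kodaira vanishing and Riemann–Roch give $h^1(F_l)=0$ and $h^0(F_l)\ge c\ell^n$. For every $l$, both $h^0(F_l)$ and $h^1(F_l)$ are at most $C(\ell+|l|)^n$, where $|l|=\sum l_{ij}$.

Write an element of $\mathcal S'$ as a polynomial in the high variables. Each nonzero coefficient has degree greater than $\epsilon\ell/B'$ in the low variables. So its leading index is not good. Since $h^1-h^0$ is subadditive in exact sequences,
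$$\dim\mathcal S/\mathcal S'\ge\sum_{l\text{ good}}c\ell^n-\sum_{l\text{ not good}}C(\ell+|l|)^n.$$

Choose $l$ uniformly in $\Sigma$. As $m\to\infty$, the vector $x_{ij}=jl_{ij}/m$ converges in law to the uniform distribution on the standard simplex in $\mathbb R^{nk}$. This is the law of $\zeta_{ij}/S$, where $\zeta_0$ and the $\zeta_{ij}$ are independent exponential variables of mean one and $S$ is their sum. As $k\to\infty$, in probability,
$$\frac{S}{nk}\to1,\qquad\frac1{h_k}\sum_j\frac{\zeta_{ij}}{j}\to1,\qquad\frac1{h_k}\Big(\zeta_0+\sum_{i,\,j\le j_1}\zeta_{ij}\Big)\to0.$$
Thus the proportion of good indices tends to one. Moreover $\mathbb E\,x_{ij}^{2n}\le(2n)!/(nk)^{2n}$ in the limit law, so the $L^{2n}$ norm of $|l|/\ell$ stays bounded. By Cauchy–Schwarz, for large $k$ and then large $m$,
$$\dim\mathcal S/\mathcal S'\ge c\,\ell^n\,\#\Sigma.\tag{3.5}$$

**Step 3. Leading Taylor terms.** Let $P\in\mathcal S\setminus\mathcal S'$. Expand $P$ at $\gamma$ in the low variables indexed by $\Xi'$ and the high variables $y_{ij}$ with $i>r$. Write $\beta$ and $l$ for the low and high exponents. Select a term with nonzero coefficient by taking, in turn, $|\beta|$ minimal, $\beta$ lexicographically maximal, $|l|$ minimal, and $l$ lexicographically maximal. High variables are ordered by $j$ and then by $i$, and in both groups the last variable is the most significant. Lemma 3.1, applied twice, shows that such a term exists and that $|\beta|\le\epsilon\ell/B'$. We claim that
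$$\sum_{i>r,\ j>j_1}b_{ij}l_{ij}\ge\Big(\kappa-\frac\eta4\Big)\ell.\tag{3.6}$$

Work on an open model $U\to Y'$ where $\gamma$ is a morphism and all flags consist of subbundles. Let $\Phi\subset J_kY\times_YU$ be the smooth subvariety where the $j_1$-jet equals that of $\gamma$. Its conormal bundle is the pullback of $J^{j_1}\Omega_Y/\Omega_Y$. By Lemma 3.1, the initial form of $P$ along $\Phi$ is a regular section of $\operatorname{Sym}^{|\beta|}N'\otimes F$. Its leading coefficient for the flag is a nonzero regular section on $\Phi$ of a line bundle $F'$ coming from $U$, with $\deg F'\le\deg F+\epsilon\ell$.

This section is represented by a polynomial in the high variables with coefficients in $\mathcal K_{j_1}$. Apply Lemma 3.1 with $L=\mathcal K_{j_1}$. The initial form along the section $\gamma$ of $\Phi\to U$ is then a regular section of $\operatorname{Sym}^{|l|}N_k\otimes F'$. The basis vector $u_{ij}$ given by the lemma lies in the span of $N_j$ and maps to $u_i\in I$. So the leading coefficient is a nonzero section of a line bundle of degree $\deg F'+\sum b_{ij}l_{ij}$. This degree is nonnegative, which proves (3.6).

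**Step 4. Counting the leading terms.** For $b\in\mathcal K_{j_0}$, express $db$ over $\mathcal K_{j_0}$ in terms of $d\mathcal K_{j_0-1}$ and the $d\partial^{j_0}y_i$, $i\le r$. Contracting with $\partial$ gives $\partial b\in\mathcal K_{j_0}+\sum_{i\le r}\mathcal K_{j_0}\partial^{j_0+1}y_i$.

Choose an ample effective divisor $G\subset Y'$ outside which $Y'\to Y$ is an open immersion, the $y_i$ are étale coordinates, and $A$ is trivial. After inverting a common denominator, we find a finitely generated algebra $R\subset\mathcal K_{j_0}$ containing $\mathcal O(Y'\setminus G)$, with
$$\partial R\subset R+\sum_{i\le r}R\,\partial^{j_0+1}y_i.$$
Fix generators of $R$. For $i\le r$ and $j>j_0$, give $\partial^jy_i$ the *reduced weight* $j-j_0$. Let $R(p,w)\subset\mathcal K$ be spanned over $\mathbb C$ by products of at most $p$ generators with a monomial in these elements of reduced weight at most $w$. Then $\partial R(p,w)\subset R(p+C,w+1)$. Hence $\partial^jy_i\in R(Cj,j)$ for all $i$ and all $j\ge1$.

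If $z$ is a local regular function on $Y$, its partial derivatives of order at most $j$ in the $y_i$ have poles bounded by $CjG$. So the coefficients of $P\in\mathcal S$ in the coordinates $y_{ij}$ have poles bounded by $CmG$. The section ring of $G$ is finitely generated, so they lie in $R(Cm,0)$. The Taylor coefficient with exponents $(\beta,l)$ therefore lies in $R(Cm,\,m-\sum jl_{ij})$.

Let $\Sigma'$ be the set of exponent vectors of total weight at most $m$ in the following $nk-s$ variables:

- the variables with $i\le r$ and $j_0<j\le k$, of weight $j-j_0$;
- the variables with $i>r$ and $j_1<j\le k$, of weight $j$.

Let $\Pi$ be the proportion of $\Sigma'$ satisfying (3.6). Filter $\mathcal S/\mathcal S'$ by leading exponents. Each graded piece embeds in $\mathcal K$ through the leading coefficient, and $\dim R(Cm,0)\le Cm^{c_0}$. With (3.4) this gives
$$\dim\mathcal S/\mathcal S'\le C\,\ell^{\,n+s-c_0}\,m^{c_0}\,\Pi\,\#\Sigma'.$$
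Comparing volumes of simplices, as $m\to\infty$,
$$\frac{\#\Sigma'}{\#\Sigma}\sim m^{-s}\frac{(nk)!}{(nk-s)!}\Big(\frac{k!}{(k-j_0)!}\Big)^r(j_1!)^{n-r}\le C\Big(\frac km\Big)^sk^{rj_0}.$$
Together with (3.5), we obtain
$$\limsup_{m\to\infty}\Pi\ge c\,k^{-c_0-rj_0}h_k^{-s}.\tag{3.7}$$

**Step 5. The large deviation bound.** As in Step 2, the left side of (3.7) is at most the probability that
$$\sum_{i>r,\ j>j_1}\frac{b_{ij}\zeta_{ij}}{j}\ge\frac{S'}{nk}\Big(\kappa-\frac\eta4\Big)h_k,$$
where $S'$ is a sum of $nk-s+1$ independent exponential variables. Outside an event of probability at most $Ce^{-ck}$, the right side is at least $(\kappa-3\eta/8)h_k$. By (3.1) and (3.3), the mean of the left side is at most $(\kappa-7\eta/8)h_k$ for large $k$. So the left side must exceed its mean by at least $\eta h_k/2$.

For $|t|\le1/2$ we have $\mathbb E\,e^{t(\zeta-1)}\le e^{t^2}$. Apply the exponential Chebyshev inequality with parameter $j_1/(2B)$. Since $\sum_{j>j_1}j^{-2}\le1/j_1$, it gives
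$$\limsup_{m\to\infty}\Pi\le e^{nj_1/4}\,k^{-\eta j_1/(4B)}+Ce^{-ck}.$$
By (3.2), this contradicts (3.7) for large $k$. ∎

## 4. Integrability of the positive part

In this section $X$ is a model that is not uniruled, and $\mathbb C(X)$ generates $\mathcal K$ as a differential field.

### 4.1. The slope filtration

For $t\le0$, let $P^t\subset\Omega$ be the union of the spans of the lattices $\Omega_Y^{>t}$. By Lemma 2.1(i) this is a directed union. Let $Q_Y$ be the image of $\Omega_Y$ in $\Omega/P^t$.

**Lemma 4.1.** *We have $\mu_{\max}(Q_Y)\le t$ for all $Y$. Moreover $\partial P^t\subset P^t$ and $dP^t\subset P^t\wedge\Omega$.*

*Proof.* The span of $\Omega_Y$ is finite-dimensional. So $Q_Y$ injects integrally into $\Omega_{Y'}/\Omega_{Y'}^{>t}$ for large $Y'$. This proves the first assertion.

The maps $\omega\mapsto\partial\omega\in\Omega/P^t$ and $\omega\mapsto d\omega\in\bigwedge^2(\Omega/P^t)$ are $\mathcal K$-linear on $P^t$. Local frames of $\Omega_Y^{>t}$ consist of regular forms on an open model. By (2.2), these maps send $\Omega_Y^{>t}$ integrally into $Q_{Y'}$ and $\bigwedge^2Q_{Y'}$ for some $Y'$. The targets have $\mu_{\max}$ at most $t$ and $2t\le t$. Both maps vanish by Lemma 2.1. ∎

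### 4.2. Absence of negative slopes

**Proposition 4.2.** *For every $t<0$ we have $P^t=\Omega$.*

*Proof.* Since $P^t$ is stable under $\partial$, it suffices to prove that $Q_X=0$. Suppose its rank is $q\ge1$. Let $\mathcal H$ be the space of $\mathbb C$-derivations of $\mathcal K$ that annihilate $P^t$. It is the dual of $\Omega/P^t$, and is closed under brackets by Lemma 4.1.

**Step 1. Taylor expansion along $\mathcal H$.** For $\phi=\sum c_a\otimes s_a\in\mathcal K\otimes_{\mathbb C}\mathbb C(X)$ and a word $w=\delta_1\cdots\delta_j$ in $\mathcal H$, put $\langle w,\phi\rangle=\sum c_a\,w(s_a)$. Let $V^j$ consist of those $\phi$ annihilated by all words of length less than $j$.

For $\phi\in V^j$, the value $\langle\delta_1\cdots\delta_j,\phi\rangle$ is $\mathcal K$-multilinear and symmetric in the $\delta_i$. It vanishes if $\delta_j$ kills $\mathbb C(X)$, and hence if any $\delta_i$ does. We obtain injections
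$$\sigma_j\colon V^j/V^{j+1}\to\operatorname{Sym}^j(Q_X)_{\mathcal K}.$$
By the Leibniz rule, multiplication by $1\otimes e$ preserves $V^j$ and multiplies $\sigma_j$ by $e$.

Let $A$ be a very ample divisor on $X$. Put $R_m=H^0(X,mA)\subset\mathbb C(X)$ and $V_m^j=V^j\cap(\mathcal K\otimes R_m)$. Give $\mathcal K\otimes R_m$ the trivial lattice. Choose models $X=Y_0\le Y_1\le\cdots$ such that $Q_{Y_i}$ is a quotient bundle of $\Omega_{Y_i}$ on $Y_{i+1}$.

A local frame of $Q_{Y_i}^*$ extends to elements of $\mathcal H$ that map the corresponding local ring of $Y_i$ into that of $Y_{i+1}$. Composing such derivations shows that $\sigma_j$ is an integral injection
$$V_m^j/V_m^{j+1}\longrightarrow Q_{Y_{j-1}}\otimes\cdots\otimes Q_{Y_0}\otimes\mathcal O(mA).$$
The source therefore has slope at most $m\deg A+jt$. Its rank $\rho_j$ is at most $\binom{j+q-1}{j}$.

**Step 2. The leaves are algebraic.** Put $V_m^\infty=\bigcap_jV_m^j$. A quotient of a trivial lattice has nonnegative degree, so $\sum_j\rho_j(m\deg A+jt)\ge0$. At least half of $\sum\rho_j$ then comes from indices $j\le2m\deg A/|t|$. Thus $V_m^\infty$ has codimension $O(m^q)$ in $\mathcal K\otimes R_m$.

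For $\delta\in\mathcal H$ we have
$$\langle w,(\delta\otimes1)\phi\rangle=\delta\langle w,\phi\rangle-\langle\delta w,\phi\rangle.$$
So $V_m^\infty$ is stable under $\delta\otimes1$. Its reduced echelon basis, with respect to a basis of $R_m$, therefore has coefficients in the field $\mathcal K^{\mathcal H}$ of elements killed by $\mathcal H$. The empty word shows that multiplication $\mathcal K\otimes R_m\to\mathcal K$ kills $V_m^\infty$. Hence $R_m$ spans a $\mathcal K^{\mathcal H}$-subspace of $\mathcal K$ of dimension $O(m^q)$.

It follows that there is a finitely generated field $k_0\subset\mathcal K^{\mathcal H}$ such that $k_1=k_0\cdot\mathbb C(X)$ has transcendence degree at most $q$ over $k_0$. We may take $k_0$ algebraically closed in $k_1$. We have $dk_0\subset P^t$. So for each model $Y$ of $k_1$, the span of $Q_Y$ is a quotient of $\Omega_{k_1/k_0}\otimes\mathcal K$ containing the span of $Q_X$. Comparing dimensions,
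$$\operatorname{trdeg}(k_1/k_0)=q,\qquad (Q_Y)_{\mathcal K}=\Omega_{k_1/k_0}\otimes\mathcal K.\tag{4.1}$$

**Step 3. The leaves are rationally connected.** Take $p\colon Z\to B$ as in (T3), and let $\mathcal E$ be the bundle (2.1). We show that $\mu_{\max}(\mathcal E)\le t$.

Cover $Z$ by finitely many affine charts on which the components of $D$ have equations $x_i$ and $p^*E$ has an equation $\tau\in k_0$. Fix an integer $N\ge1$. Choose a birational model $Y\ge Z$ on which all the functions $x_i^a/\tau^b$, with $1\le a\le N$ and $0\le b\le N$, are morphisms to $\mathbb P^1$. Choose a birational model $Y'\ge Y$ on which $Q_Y$ is a vector bundle.

Let $v$ be the order along a prime divisor of $Y'$, and take a chart containing its centre on $Z$. Since $0\le v(x_i)\le v(\tau)$, Dirichlet's approximation theorem gives $a,b$ as above with $|av(x_i)-bv(\tau)|\le v(\tau)/N$. One of the functions $y=(x_i^a/\tau^b)^{\pm1}$ is regular at the centre of $v$ on $Y$. It satisfies
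$$0\le v(y)\le v(\tau)/N,\qquad dy=\pm a\,y\,\frac{dx_i}{x_i}\quad\text{in }\Omega_{k_1/k_0}.$$

The bundle $\mathcal E$ is generated by regular forms and the $dx_i/x_i$. Let $G$ be the integral part of $1/N$ times the pullback of $E$ to $Y'$. By (4.1) and the last display, $\mathcal E(-G)\subset Q_Y$ in codimension one on $Y'$, and hence everywhere. So $\mu_{\max}(\mathcal E)\le t+(\deg E)/N$. Now let $N\to\infty$.

The foliation of $Z$ by the fibres of $p$ contains $\mathcal E^*$ and has the same rank. Its minimal slope is therefore at least $|t|>0$. By (T2), a general fibre is rationally connected of dimension $q\ge1$. Since $k_1=k_0\cdot\mathbb C(X)$, these fibres map birationally to subvarieties covering a dense subset of $X$. Then $X$ is uniruled, a contradiction. ∎

### 4.3. The foliation

**Theorem 4.3.** *The space $P^0$ is finite-dimensional, satisfies $dP^0\subset P^0\wedge\Omega$, and is annihilated by contraction with $\partial$. If $\deg K_X>0$, it meets the span of $\Omega_X$ nontrivially.*

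*Proof.* Integrability is Lemma 4.1. Contraction with $\partial$ maps $\Omega_Y$ integrally to the trivial lattice by (2.2), so it kills $\Omega_Y^{>0}$. If $\deg K_X>0$, then $\Omega_X^{>0}\ne0$.

Let $W_j$, $j_0$ and $r$ be defined for the model $X$. We show that $P^0\subset W_{j_0}$. Otherwise the span of some $\Lambda=\Omega_{Y_0}^{>0}$ contains an element of $W_i\setminus W_{i-1}$ with $i>j_0$. The derivatives of this element are linearly independent. Hence $r\ge1$ and $\operatorname{rk}\Lambda^{(j)}\ge j$.

Put $\mu=\mu_{\min}(\Lambda)>0$ and $t=-\mu/(2r)$. By Proposition 4.2 there is a model $Y\ge Y_0,X$ such that the span of $\Lambda'=\Omega_Y^{>t}$ contains $W_0$. We have $\Lambda\subset\Lambda'\subset\Omega_Y$. The spans of $\Lambda'^{(j)}$ and $\Omega_Y^{(j)}$ lie between $W_j$ and $W_{j+O(1)}$, so both have dimension $rj+O(1)$ by (2.4).

Apply Proposition 3.2 to $Y$ with $\eta=\mu/4$. The images of $\Lambda^{(j)}$ and $\Lambda'^{(j)}$ filter $M_j$ in three steps. By (2.3), the graded lattices satisfy the following bounds.

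- The first has rank at least $j-O(1)$ and slope at least $\mu$.
- The second has rank at most $rj+O(1)$ and slope at least $t$.
- The third has bounded rank and slope at least $\mu_{\min}(\Omega_Y)$.

Thus $\deg M_j\ge(\mu+rt)j-O(1)=\mu j/2-O(1)$. This contradicts Proposition 3.2. ∎

## 5. Degeneracy of curves

### 5.1. From curves to a degree

Fix $X$, $H$ and $\varepsilon$ as in Theorem B. Let $\mathcal C$ be the set of entire curves violating (i) and of compact curves violating (ii) with $c=1$. For $f\colon S_f\to X$ in $\mathcal C$ we choose a meromorphic vector field $\partial_f$ on $S_f$, and define a normalized degree $d_f(\phi,L)$ for holomorphic maps $\phi$ from $S_f$ to projective varieties.

If $S_f$ is compact of genus $g$, Riemann–Roch gives $\partial_f\ne0$ with at most $3g$ poles. Put $d_f(\phi,L)=\deg\phi^*L/\deg f^*H$ and $\delta_f=3g/\deg f^*H$.

If $S_f=\mathbb C$, take $\partial_f=d/dz$ and $\delta_f=0$. Choose an ultrafilter on $(1,\infty)$ containing the set where (i) fails and every set whose complement has finite measure. Let $d_f(\phi,L)$ be the limit of $T_{\phi,L}(r)/T_{f,H}(r)$ along it. We only use maps $\phi$ for which these limits are finite.

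In both cases $d_f(f,K_X)\ge\varepsilon$. Also $d_f(\phi,D)\ge0$ when $D$ is effective and does not contain the image of $\phi$. For entire curves this is the first main theorem.

For $\phi\colon S_f\to Y$ with $Y$ smooth, the derivative $\partial_f\phi$ maps $S_f$ to the projective completion $\overline{T_Y}$. Let $D_\infty$ be its divisor at infinity. Then
$$d_f(\partial_f\phi,D_\infty)\le\delta_f.\tag{5.1}$$
This is clear for compact curves. For entire curves the relevant characteristic is, up to $O(1)$, half the circle mean of $\log(1+|\phi'|^2)$. Let $T$ be the characteristic of $\phi$ for a Kähler form. The circle mean of $|\phi'|^2$ is a constant multiple of $(rT')'/r$. For each $a>0$, two applications of Borel's growth lemma bound it by $Cr^a(1+T)^{(1+a)^2}$ outside a set of finite measure. Now (5.1) follows from concavity of the logarithm and $\log r=O(T_{f,H}(r))$.

**Lemma 5.1.** *Let $\mathcal U$ be an ultrafilter on $\mathcal C$ with $\lim_{\mathcal U}\delta_f=0$. Assume that each proper closed subset of $X$ contains $f(S_f)$ only for a $\mathcal U$-negligible set of $f$. Let $\mathcal K$ be the differential field generated by $\mathbb C(X)$ in the ultraproduct of the fields of meromorphic functions on the $S_f$. Then $\mathcal K$ has a degree for which $\partial$ is tame and $\deg K_X\ge\varepsilon$.*

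*Proof.* The second assumption makes $\mathbb C(X)$ a subfield of the ultraproduct. For a model $Y$, representatives of affine coordinates satisfy the equations of $Y$ for almost every $f$. They define maps $f_Y\colon S_f\to Y$. For almost every $f$ these maps are compatible with a given morphism of models, and their images are not contained in a given proper closed subset. Put
$$\deg L=\lim_{\mathcal U}d_f(f_Y,L).$$

We check that this limit is finite. For a meromorphic function $u$, put $h_f(u)=d_f(u,\mathcal O_{\mathbb P^1}(1))$. This height is subadditive under sums and products and is invariant under inversion. Applying (5.1) to $\mathbb P^1$ gives $h_f(\partial_fu)\le2h_f(u)+\delta_f$. So every element of $\mathcal K$ has height bounded independently of $f$, for almost every $f$. This bounds the degrees of very ample line bundles, and hence of all line bundles. Thus $\deg$ is a degree, and $\deg K_X\ge\varepsilon$.

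For a model $Y$, the derivation is a $\mathcal K$-point of $T_Y$. Let $Y'$ resolve the closure of its image in $\overline{T_Y}$. By (5.1), the pullback of $D_\infty$ to $Y'$ has degree zero. Its complement maps to $T_Y$, and so satisfies (2.2). ∎

### 5.2. Proofs of the main theorems

*Proof of Theorem B.* Suppose the theorem fails. For each $c\ge1$ and each finite collection of foliated families, consider the curves in $\mathcal C$ that violate (i) or (ii) and are carried by none of these families. These sets are nonempty, and the intersection of any two contains a third. Let $\mathcal U$ be an ultrafilter containing them all.

A proper closed subset of $X$ is a finite union of smooth locally closed subvarieties. Each is a foliated family with one leaf, and one of them carries any curve contained in the subset. Also $\deg f^*K_X\le C\deg f^*H$ for a fixed $C$, so a compact curve violating (ii) has $\delta_f\le3C/c$. Hence Lemma 5.1 applies.

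By Theorem 4.3, $P^0$ is the span of $\Omega_Y^{>0}$ for some model $Y\ge X$. Choose a model $Z\ge Y$ on which this lattice is a subbundle of the pullback of $\Omega_Y$, and let $\pi\colon Z\to X$ be the projection. Then $P^0$ has a basis of rational one-forms $\omega_1,\dots,\omega_p$ on $Z$. They satisfy
$$d\omega_a\wedge\omega_1\wedge\dots\wedge\omega_p=0,$$
so they define a foliation $\mathcal G$. Their span meets that of $\pi^*\Omega_X$ nontrivially. Hence $d\pi|_{\mathcal G}$ has generic rank less than $\dim X$. On a dense open subset $Z^\circ$ we obtain a foliated family.

Contraction with $\partial$ kills each $\omega_a$. So for almost every $f$, the lift $f_Z$ meets $Z^\circ$ and satisfies $f_Z^*\omega_a=0$ for all $a$. The set $f_Z^{-1}(Z^\circ)$ is connected and has discrete complement, so it maps into one leaf. Thus this family carries almost every $f$, contrary to the choice of $\mathcal U$. ∎

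*Proof of Theorem A.* A variety of general type is not uniruled. Write $mK_X\sim H+E$ with $E$ effective, and apply Theorem B with $\varepsilon=1/(2m)$. Add the smooth strata of $E$ to the list of families. An entire curve not contained in $E$ has $mT_{f,K_X}\ge T_{f,H}-O(1)$, so it violates (i) and is carried. A compact curve that is not carried satisfies $\deg f^*H\le2mcg$ by (ii). ∎

*Proof of Theorem C.* Apply Lemma 5.1 to the principal ultrafilter at $f$, and construct $Y$, $Z$ and $\mathcal G$ as above. The lift $\tilde f=f_Z$ is Zariski dense and tangent to $\mathcal G$. On $Z$, the bundle $\Omega_Y^{>0}$ maps to $N_{\mathcal G}^*$ by a generic isomorphism. It has the largest degree among the subspaces of $\Omega_Y$, and $\Omega_X\subset\Omega_Y$. Therefore
$$\deg\det N_{\mathcal G}^*\ge\deg\Omega_Y^{>0}\ge\deg K_X\ge\varepsilon.$$
The degree of $H_Z$ is finite, and every set in the chosen ultrafilter of radii has infinite measure. The assertion follows. ∎

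## 6. Applications

### 6.1. Lang's conjecture

Consider the following statement.

**(M)** If a Zariski dense entire curve $\tilde f$ in a smooth projective variety $Z$ is tangent to a foliation $\mathcal G$, then for every ample $H_Z$ and every $\varepsilon>0$ we have $T_{\tilde f,\det N_{\mathcal G}}(r)\ge-\varepsilon T_{\tilde f,H_Z}(r)$ outside a set of finite measure.

This is the analogue of McQuillan's inequality for surface foliations with reduced singularities [McQ98, Bru99]. It makes no assumption on the canonical bundle. We do not prove it.

**Corollary 6.1.** *Statement (M) implies the Green–Griffiths conjecture. It also implies that a projective variety is hyperbolic if and only if all its positive-dimensional subvarieties are of general type.*

*Proof.* A Zariski dense entire curve in a variety of general type violates (i) for small $\varepsilon$. Theorem C then contradicts (M). Applying this to a resolution of the Zariski closure of an entire curve gives one implication of the second assertion. The other is [QT26, Theorem B]. ∎

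### 6.2. Distributions and function fields

Let $\xi_1,\dots,\xi_d$ be generically independent rational vector fields on a smooth projective variety $Z$. A Zariski dense entire curve $\phi$ with $\phi'=\sum u_i\,\xi_i(\phi)$ is a *generic integral curve* if the functions $u_{ij}=u_i^{(j)}$, $j\ge0$, are algebraically independent over $\mathbb C(Z)$. Thus it satisfies no differential equation beyond tangency to the distribution.

**Corollary 6.2.** *Let $\pi\colon Z\to X$ be a morphism to a smooth projective variety of general type and positive dimension. Suppose the $\xi_i$ and their iterated brackets span a space mapping onto $T_X$ at a general point. Then there is no generic entire integral curve.*

*Proof.* Suppose $\phi$ is one. Lemma 5.1 and Theorem 4.3, applied to $\pi\circ\phi$, give a space $P^0$. Extend it to the differential field $\mathcal K'=\mathbb C(Z)(u_{ij})$, where
$$\partial=\sum_iu_{i0}\,\xi_i+\sum_{i,j}u_{i,j+1}\frac{\partial}{\partial u_{ij}}.$$
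The derivations of $\mathcal K'$ annihilating $P^0$ form a Lie algebra. It contains $\partial$, and it contains $\partial/\partial u_{ij}$ for large $j$ because $P^0$ is finite-dimensional. Repeated brackets with $\partial$ give all the $\partial/\partial u_{ij}$ and then the $\xi_i$. So it contains their iterated brackets. Hence $P^0$ meets the span of $\Omega_X$ trivially, a contradiction. ∎

**Corollary 6.3.** *Let $X\to B$ be a fibration from a smooth projective variety to a smooth curve of positive genus, with general fibre of general type. Let $H$ be ample on $X$. There are a constant $c$ and finitely many foliated families such that every compact curve $f$ of genus $g$ and degree $e$ over $B$, carried by none of them, satisfies $\deg f^*H\le c(g+e)$.*

*Proof.* Rational curves lie in fibres, so $X$ is not uniruled. For a fibre $F$ and large $a$, the divisor $K_X+aF$ is big. Write $m(K_X+aF)\sim H+E$ with $E$ effective. A curve not contained in $E$ satisfies $\deg f^*H\le m\deg f^*K_X+mae$. Apply Theorem B with $\varepsilon=1/(2m)$, and add the strata of $E$. ∎
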